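\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}

\newcommand{\sE}{\mathscr E}\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}\newcommand{\sO}{\mathscr O}
\newcommand{\sQ}{\mathscr Q}\newcommand{\sR}{\mathscr R}
\newcommand{\sV}{\mathscr V}\newcommand{\sEnd}{\mathscr{E}\!nd}
\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\wtilde}{\widetilde}\newcommand{\what}{\widehat}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\ch}{ch}
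\DeclareMathOperator{\En}{En}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Ext}{Ext}

\title{Semistable sheaves with small Chern numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known flatness criteria for semistable sheaves require a Chern number to
vanish. On a normal projective variety of dimension $n$ whose smooth locus has
finite fundamental group, we show that it is enough for this number to be
smaller than a constant times $(\rank)^{1/(n-1)}$. We also obtain a
Bogomolov-Gieseker inequality of the form
$\Delta\cdot H^{n-2}\ge\delta\cdot(\rank)^{n/(n-1)}$ for stable sheaves. Both
exponents are optimal, and the criterion fails on every manifold with infinite
algebraic fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n\ge2$, polarised by an
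ample divisor $H$. If $\sE$ is a semistable vector bundle of degree zero, then
$$
\eta(\sE):=-\ch_2(\sE)\cdot H^{n-2}
$$
is non-negative, and a theorem of Simpson says that $\sE$ is flat if this number
vanishes, \cite[Cor.~3.10]{Sim92}. Greb, Kebekus and Peternell carried the
criterion over to reflexive sheaves on $\mathbb Q$-factorial varieties with
canonical singularities, where flatness holds after a quasi-\'etale cover, and to
movable polarisations on surfaces, \cite[Thms.~1.2 and 6.2]{GKP16}. There are
now versions for klt varieties \cite{LT18}, for K\"ahler klt spaces
\cite{ZZZ26}, for the smooth locus of a normal variety \cite{Che25}, and for nef
and big classes \cite{Jin26}.

In all of these results the Chern number has to be exactly zero. For a sheaf of
large rank this is a severe requirement, since one expects $\eta$ to grow with
the rank. The present paper replaces the equality by an inequality, and finds
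the exact order of growth that can be allowed.

\subsection{Outline of the paper}

On a normal variety we compute Chern numbers as in \cite{GKP16}. That is, we fix
a resolution $\pi:\wtilde X\to X$ and, for a reflexive sheaf $\sE$ of rank $r$,
set
$$
\eta(\sE):=-\ch_2\bigl(\pi^{[*]}\sE\bigr)\cdot(\pi^*H)^{n-2},\qquad
\Delta_H(\sE):=\Delta\bigl(\pi^{[*]}\sE\bigr)\cdot(\pi^*H)^{n-2},
$$
where $\Delta=2r\,c_2-(r-1)c_1^2$. If $\pi_1(X_{\reg})$ is finite, the universal
cover of $X_{\reg}$ extends to a quasi-\'etale Galois cover, which we denote by
$\gamma:\what X\to X$.

\subsubsection{Flatness criteria}
Our main result says that a semistable sheaf is flat, apart from a direct
summand whose rank is controlled by $\eta$ alone.

\begin{thm}[Effective flatness criterion = Theorem~\ref{thm:flat}]\label{thm:A}
Let $X$ be a normal projective variety of dimension $n\ge2$ such that
$\pi_1(X_{\reg})$ is finite. Fix an ample divisor $H$ and a resolution $\pi$.
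Then there is a constant $C$ such that every $H$-semistable reflexive sheaf
$\sE$ with $c_1(\sE)\cdot H^{n-1}=0$ splits as
$$
\sE\cong\sF\oplus\sR,\quad\text{where $\gamma^{[*]}\sF$ is free and }
\rank\sR\le C\cdot\eta(\sE)^{n-1}.
$$
In particular, if $\sE$ is indecomposable (for instance, stable) and
$$
\eta(\sE)<\bigl(\rank\sE/C\bigr)^{1/(n-1)},
$$
then $\gamma^{[*]}\sE$ is free. If $X$ is klt, the same holds with $\eta$ defined
by the orbifold Chern character.
\end{thm}

\begin{rem}[Comparison with the known criteria]
By the Hodge index theorem, $0\le\eta\le(c_2-c_1^2)\cdot(\pi^*H)^{n-2}$. The
hypothesis of \cite[Thm.~1.2]{GKP16} thus falls under the case $\eta=0$, and
that of \cite{LT18} is the orbifold analogue. Theorem~\ref{thm:A} puts no
condition on the singularities, and is new already for manifolds. It applies to
all simply connected manifolds and, by \cite{Bra21}, to all klt Fano varieties.
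\end{rem}

\subsubsection{Bogomolov-Gieseker inequalities}
There is a companion result for sheaves of arbitrary slope.

\begin{thm}[Strong Bogomolov-Gieseker inequality = Theorem~\ref{thm:BGI}]\label{thm:B}
In the setting of Theorem~\ref{thm:A}, there is a number $\delta>0$ such that
every $H$-stable reflexive sheaf $\sE$ of rank $r>|\pi_1(X_{\reg})|$ satisfies
$$
\Delta_H(\sE)\ge\delta\cdot r^{n/(n-1)}.
$$
\end{thm}

For simply connected surfaces, Corollary~\ref{cor:mov} extends this to all
movable polarisations of positive square.

\begin{rem}[Surfaces]
For $n=2$ the inequality reads $\Delta\ge\delta r^2$. This is classical on
$\bP^2$ and on K3 surfaces, where stability controls $\Ext^2(\sE,\sE)$, see
\cite{DLP85,Muk87}. Douglas, Reinbacher and Yau proposed an inequality of this
shape, with a specific constant, for simply connected surfaces with ample or
trivial canonical class \cite{DRY06}. Koseki improved the Bogomolov-Gieseker
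inequality for hypersurfaces \cite{Kos20}.

Fu, Li and Zhao conjectured that the Le Potier function of a surface with $q=0$
is discontinuous at zero \cite{FLZ22}, and Dell found counterexamples with
infinite fundamental group \cite{Del23}. Theorem~\ref{thm:B} proves the
conjecture when the fundamental group is finite. Indeed, a stable sheaf of small
non-zero slope $\mu$ has large rank, so that
$\ch_2/r\le\mu^2/(2H^2)-\delta/2$.
\end{rem}

\subsubsection{Optimality}
Neither the exponents nor the assumption on the fundamental group can be
improved in any essential way.

\begin{thm}[Optimality = Theorem~\ref{thm:opt}]\label{thm:C}
Let $X$ be any projective manifold of dimension $n\ge2$, with an ample divisor
$H$.
\begin{enumerate}
\item There are $H$-stable reflexive sheaves with $c_1=0$, of arbitrarily large
  rank $r$, such that $0<\eta\le\mathrm{const}\cdot r^{1/(n-1)}$.
\item If the algebraic fundamental group of $X$ is infinite, there are
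  $H$-semistable reflexive sheaves with $c_1\equiv0$, with fixed $\eta$ and of
  arbitrarily large rank, that have no non-zero flat direct summand.
\end{enumerate}
\end{thm}

Among manifolds with residually finite fundamental group, a splitting into a flat
summand and a summand of rank at most $C\eta^{n-1}$ is therefore always possible
if and only if that group is finite. We do not settle the case of an infinite
fundamental group with finite profinite completion, and our constants are not
explicit.

\subsubsection{Method of proof}
Section~\ref{sec:conn} shows that a unitary connection on a simply connected
manifold is close to trivial, with an error that is linear in its Yang-Mills
energy and independent of the rank. This is an $L^2$ version of Gromov's
observation that simply connected manifolds have finite K-area
\cite[Sect.~4]{Gro96}. In Section~\ref{sec:surf} we deduce an \emph{upper} bound
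for spaces of sections on a surface. By Serre duality and Riemann-Roch, it turns
into a \emph{lower} bound. In Section~\ref{sec:flat} these sections are lifted to
$X$.

The algebraic tools are adapted from known arguments. The restriction estimate
of Section~\ref{sec:energy} is a variant of Langer's \cite[Thm.~3.1]{Lan04}, and
Proposition~\ref{prop:twist}(3) follows the use of Bogomolov instability by
Mumford and Reider, cf.~\cite{Rei88}.

\subsection{Global assumptions}

All varieties are complex and all sheaves are coherent. We write
$f^{[*]}\sE:=(f^*\sE)^{**}$. An open set is \emph{big} if its complement has
codimension at least two. \emph{Very general} means generic over a countable
field of definition of the data at hand. The letter $C$ denotes positive
constants that may change from line to line. They never depend on the sheaf under
discussion, and in particular not on its rank.

\section{The energy of a sheaf}\label{sec:energy}

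\subsection{Definition and elementary properties}

\begin{setting}\label{set:en}
Let $Y$ be a projective manifold of dimension $m\ge2$ and let $L$ be a nef
divisor. We abbreviate $x\cdot y\cdot L^{m-2}$ to $x\cdot y$, and identify
$\ch_2$ and $\Delta$ with their degrees against $L^{m-2}$. Slopes with respect to
a nef class $\beta$ are taken with respect to the movable class $\beta L^{m-2}$.
We call $\beta$ a \emph{polarisation} if $\beta^2>0$ and if, for $m>2$, it is
proportional to a rational class.
\end{setting}

We use three known facts. Harder-Narasimhan and Jordan-H\"older filtrations exist
for movable classes, \cite[Sect.~2]{GKP16}. Reflexive tensor products of
semistable sheaves are semistable, \cite[Thm.~4.2]{GKP16}. A torsion-free sheaf
that is semistable for a polarisation has $\Delta\ge0$, \cite[Thm.~3.2]{Lan04}
and \cite[Thm.~5.1]{GKP16}.

\begin{defn}[Slope vector and energy]
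Let $\sE$ be torsion-free of rank $r$. Its \emph{slope vector}
$\vec\mu_\beta(\sE)=(\mu_1\ge\dots\ge\mu_r)$ lists the Harder-Narasimhan slopes,
each repeated according to its rank. If $\beta$ is a polarisation, the
\emph{energy} of $\sE$ is
$$
\En_\beta(\sE):=-\ch_2(\sE)+\|\vec\mu_\beta(\sE)\|^2/\beta^2,
\quad\text{where }\|\vec\mu\|^2=\textstyle\sum\mu_i^2.
$$
\end{defn}

For a semistable sheaf of degree zero, the energy is $-\ch_2$. For a class $\xi$,
set $|\xi|_\beta^2:=2(\xi\cdot\beta)^2/\beta^2-\xi^2$. By the Hodge index theorem
this is at least $(\xi\cdot\beta)^2/\beta^2$, and it is a positive definite form
if $m=2$. Take any refinement of the Harder-Narasimhan filtration with semistable
factors $\sG_j$ of rank $r_j$, and write $\xi_j:=c_1(\sG_j)/r_j$. Then
\begin{equation}\label{eq:en}
\En_\beta(\sE)=\sum_j\En_\beta(\sG_j)
=\sum_j\Bigl(\frac{\Delta(\sG_j)}{2r_j}+\frac{r_j}{2}|\xi_j|_\beta^2\Bigr).
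\end{equation}
All terms are non-negative. In particular,
\begin{equation}\label{eq:bg}
\|\vec\mu_\beta(\sE)\|^2\le2\beta^2\cdot\En_\beta(\sE)
\quad\text{and}\quad
2\beta^2\cdot\ch_2(\sE)\le\|\vec\mu_\beta(\sE)\|^2.
\end{equation}

Now take an arbitrary filtration with torsion-free factors, and keep the notation
$r_j$, $\xi_j$. For any nef $\beta$ and any real numbers $w_1\ge w_2\ge\cdots$,
we have
\begin{equation}\label{eq:filt}
\|\vec\mu_\beta(\sE)\|^2\ge\sum_j r_j\bigl(2w_j\,(\xi_j\cdot\beta)-w_j^2\bigr).
\end{equation}
Indeed, a subsheaf of rank $\ell$ has degree at most $\mu_1+\dots+\mu_\ell$. If
$\vec w$ lists each $w_j$ exactly $r_j$ times, summation by parts gives
$\langle\vec\mu,\vec w\rangle\ge\sum r_jw_j(\xi_j\cdot\beta)$. It remains to use
$\|\vec\mu-\vec w\|^2\ge0$.

\subsection{Change of polarisation}

\begin{lem}[Comparison of energies]\label{lem:change}
Let $\beta,\beta'$ be polarisations, and define $\rho\ge0$ by
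$\cosh\rho=\beta\cdot\beta'/\sqrt{\beta^2\,\beta'^2}$. Then
$\En_{\beta'}(\sE)\le e^{2\rho}\En_\beta(\sE)$ for every torsion-free $\sE$.
\end{lem}

\begin{proof}
The energy is unchanged when the polarisation is rescaled. If $\rho=0$, the Hodge
index theorem shows that $\beta$ and $\beta'$ define proportional slopes.
Otherwise, they span a hyperbolic plane. Choose a basis $n_1,n_2$ with $n_i^2=0$
and $n_1\cdot n_2=1$ such that the classes $\beta_\tau:=e^\tau n_1+e^{-\tau}n_2$
run from $\beta$ to $\beta'$ for $\tau\in[0,\rho]$. Write $\En(\tau)$ for the
corresponding energy.

Consider the Harder-Narasimhan filtration for $\beta_\tau$. Set
$x_j:=e^\tau\xi_j\cdot n_1$ and $y_j:=e^{-\tau}\xi_j\cdot n_2$. The Hodge index
theorem gives $\xi_j^2\le2x_jy_j$, so \eqref{eq:en} implies
$\sum r_j(x_j^2+y_j^2)\le2\En(\tau)$. Applying \eqref{eq:filt} to
$\beta_{\tau+h}$ with $w_j:=x_j+y_j$, we find
\begin{align*}
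\En(\tau+h)&\ge\En(\tau)+\sum r_j(x_j+y_j)\bigl((e^h-1)x_j+(e^{-h}-1)y_j\bigr)\\
&\ge\bigl(1-2|h|-Ch^2\bigr)\En(\tau).
\end{align*}
Subdivide $[0,\rho]$ finely at points where $\beta_\tau$ is a polarisation, and
multiply these inequalities. In the limit, $\En(0)\ge e^{-2\rho}\En(\rho)$.
\end{proof}

\subsection{Restriction to hypersurfaces}

\begin{prop}[Energy of a restriction]\label{prop:restr}
Assume that $d:=L^m>0$, and let $D$ be a very general member of a basepoint-free
linear system in $|L|$. Then every torsion-free $\sE$ satisfies
$$
\|\vec\mu_L(\sE|_D)\|^2\le8d\cdot\En_L(\sE).
$$
If $m\ge3$, it follows that $\En_L(\sE|_D)\le9\En_L(\sE)$.
\end{prop}

\begin{proof}
Blow up the base locus of a general pencil, so that $D$ becomes a very general
fibre of a morphism to $\bP^1$. Replace $L$ and $\sE$ by their pull-backs, modulo
torsion. This changes neither $\vec\mu_L$ nor $\En_L$. In the notation of
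Setting~\ref{set:en}, we have $D^2=0$ and $L\cdot D=d$. For $t\in\mathbb N$, the
polarisation $\beta':=L+tD$ thus has $\beta'^2=d(1+2t)$ and $e^{2\rho}=1+2t$. By
\eqref{eq:bg} and Lemma~\ref{lem:change},
$$
\|\vec\mu_{\beta'}(\sE)\|^2\le2d(1+2t)^2\En_L(\sE).
$$
The Harder-Narasimhan filtration on the geometric generic fibre is unique. It is
therefore induced by a filtration of $\sE$, with slopes $\nu_j=\xi_j\cdot D$.
Inequality~\eqref{eq:filt} with $w_j:=t\nu_j$ gives
$\|\vec\mu_{\beta'}(\sE)\|^2\ge t^2\|\vec\mu_L(\sE|_D)\|^2-O(t)$. Let $t$ tend to
infinity. For the last assertion, note that restriction to $D$ preserves both
$\ch_2$ and $d$.
\end{proof}

\section{Connections of small curvature}\label{sec:conn}

In this section, $|\cdot|$ is the Hilbert-Schmidt norm, not normalised by the
rank. It is invariant under left and right multiplication by unitary maps.

\begin{thm}[Approximate trivialisation]\label{thm:triv}
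Let $M$ be a compact, simply connected Riemannian manifold. There is a constant
$C$ with the following property. If $G$ is a Hermitian vector bundle of any rank
$r$, with a unitary connection $\nabla$ of curvature $F$, then there is a smooth
bundle map $\Phi:M\times\bC^r\to G$, of operator norm at most one at every point,
such that
$$
\int_M\Bigl(|\nabla\Phi|^2+\tr(1-\Phi\Phi^*)\Bigr)\le C\int_M|F|^2.
$$
\end{thm}

\subsection{Proof of Theorem~\ref{thm:triv}}

\subsubsection*{Step 1: Setup}
Write $\mathcal Y:=\int_M|F|^2$. Fix a finite cover by geodesic balls $B_i$ of the
same radius, so small that the concentric balls $3B_i$ are Euclidean balls in
normal coordinates. If $B_i$ meets $B_j$, then $B_i\cup B_j\subset3B_i\cap3B_j$.
Since the $B_i$ are connected, $\pi_1(M)$ surjects onto the fundamental group of
the nerve of the cover. The nerve is thus simply connected.

\subsubsection*{Step 2: Local frames}
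Let $B:=3B_i$. For $p\in B$, let $u_p:B\times\bC^r\to G|_B$ be a unitary frame
that is parallel along all segments issuing from $p$. The formula for the
variation of parallel transport gives
$$
|\nabla u_p|(x)\le C\int_0^1|F|\bigl((1-t)p+tx\bigr)\,dt .
$$
Square this and integrate over $(p,x)\in B\times B$. Change variables in $x$ for
$t\ge\frac12$, and in $p$ for $t\le\frac12$. We obtain
$\int_B\int_B|\nabla u_p|^2\le C\mathcal Y$. A suitable choice of $p$ hence gives a
unitary frame $u_i$ on $3B_i$ with
\begin{equation}\label{eq:frame}
\int_{3B_i}|\nabla u_i|^2\le C\mathcal Y.
\end{equation}

\subsubsection*{Step 3: Transition functions}
Suppose that $i<j$ and that $B_i$ meets $B_j$. The map $g:=u_i^{-1}u_j:B_i\to U(r)$
satisfies $\int|dg|^2\le C\mathcal Y$. The Poincar\'e inequality, applied to each
matrix entry, gives $\iint|g(x)-g(y)|^2\le C\mathcal Y$. Choosing $y$ suitably and
setting $c_{ij}:=g(y)$, $c_{ji}:=c_{ij}^{-1}$, we get constant unitary matrices
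with
$$
\int_{B_i\cap B_j}|u_j-u_ic_{ij}|^2\le C\mathcal Y.
$$
A non-empty triple intersection has positive volume. On every triangle of the
nerve we therefore have $|c_{ij}c_{jk}c_{ki}-1|\le C\sqrt{\mathcal Y}$.

Multiply the $u_i$ by constant unitary matrices so that $c_{ij}=1$ on a spanning
tree of the nerve. Each remaining edge closes up to a loop. This loop is a product
of conjugates of boundaries of triangles, with a number of factors that depends
only on the cover. By invariance of the norm, $|c_{ij}-1|\le C\sqrt{\mathcal Y}$
for all edges. Consequently,
\begin{equation}\label{eq:trans}
\int_{B_i\cap B_j}|u_i-u_j|^2\le C\mathcal Y.
\end{equation}

\subsubsection*{Step 4: Conclusion}
Let $(\chi_i)$ be a fixed partition of unity subordinate to $(B_i)$, and set
$\Phi:=\sum\chi_iu_i$. This is a convex combination of unitary maps, so it has
operator norm at most one. On $B_j$ we have
$$
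\nabla\Phi=\sum_i\chi_i\nabla u_i+\sum_id\chi_i\otimes(u_i-u_j),\qquad
\tr(1-\Phi\Phi^*)=\frac12\sum_{i,k}\chi_i\chi_k|u_i-u_k|^2 .
$$
The theorem follows from \eqref{eq:frame} and \eqref{eq:trans}. \qed

\section{Cohomology estimates on surfaces}\label{sec:surf}

Throughout this section, $T$ is a smooth, simply connected, projective surface
and $A$ is an ample divisor on $T$.

\begin{thm}[Upper bound for sections]\label{thm:upper}
Given $\sL\in\Pic(T)$, there is a constant $C$ such that every torsion-free sheaf
$\sG$ of rank $r$ satisfies
$$
h^0(\sG\otimes\sL)\le r\cdot h^0(\sL)+C\cdot\En_A(\sG).
$$
\end{thm}

\subsection{Proof of Theorem~\ref{thm:upper}}

\subsubsection*{Step 1: Setup}
The left side is subadditive in exact sequences. By \eqref{eq:en}, we may thus
assume that $\sG$ is stable, of slope $\mu$. Passing to the double dual does not
decrease $h^0$ and does not increase the energy, so we may also assume that $\sG$
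is locally free.

Fix a K\"ahler form in the class $A$ and a Hermitian metric on $\sL$. By
Donaldson's theorem \cite{Don85}, the bundle $\sG$ has a Hermite-Einstein metric.
If $F$ is its curvature, the Chern-Weil formula says that $\int_T|F|^2$ is a fixed
multiple of $-\ch_2(\sG)+r\mu^2/A^2=\En_A(\sG)$.

\subsubsection*{Step 2: Pointwise bounds}
The mean curvature of $\sG\otimes\sL$ has operator norm at most $C(1+|\mu|)$. For
a holomorphic section $s$, the Laplacian of $|s|^2$ is therefore bounded below by
$-C(1+|\mu|)|s|^2$. The scalar mean value inequality in real dimension four gives
$$
\sup|s|^2\le C(1+|\mu|)^2\int_T|s|^2 .
$$
In other words, the evaluation map
$\mathrm{ev}_x:H^0(\sG\otimes\sL)\to(\sG\otimes\sL)_x$ has operator norm at most
$C(1+|\mu|)$. Let $s_1,\dots,s_N$ be an $L^2$-orthonormal basis of
$H^0(\sG\otimes\sL)$. Then $N=\int_T|\mathrm{ev}_x|^2\le Cr(1+|\mu|)^2$. If
$|\mu|\ge1$, this is at most $C\En_A(\sG)$ by \eqref{eq:bg}, and we are done. We
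assume from now on that $|\mu|\le1$.

\subsubsection*{Step 3: Counting sections}
Let $\Phi$ be the map of Theorem~\ref{thm:triv}, and consider the smooth sections
$t_i:=\Phi^*s_i$ of $\sL^{\oplus r}$. We have
$\bar\partial t_i=(\bar\partial\Phi^*)s_i$. Since $\mathrm{ev}_x$ is bounded in
operator norm and $1-\Phi\Phi^*\ge0$, we obtain
\begin{align*}
\sum_i\|\bar\partial t_i\|^2
&=\int_T|\bar\partial\Phi^*\circ\mathrm{ev}_x|^2
\le C\int_T|\nabla\Phi|^2\le C\En_A(\sG),\\
\sum_i\bigl(1-\|t_i\|^2\bigr)
&=\int_T\tr\bigl((1-\Phi\Phi^*)\,\mathrm{ev}_x\mathrm{ev}_x^*\bigr)
\le C\int_T\tr(1-\Phi\Phi^*)\le C\En_A(\sG).
\end{align*}
Let $\Pi$ be the orthogonal projection to $H^0(\sL)^{\oplus r}$. The
$\bar\partial$-Laplacian of the fixed bundle $\sL$ has discrete spectrum, so
$\|t-\Pi t\|^2\le C\|\bar\partial t\|^2$, with $C$ independent of $r$. Hence
$$
N\le\sum_i\|\Pi t_i\|^2+C\En_A(\sG).
$$
The sum is the squared Hilbert-Schmidt norm of the map
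$\Pi\Phi^*:H^0(\sG\otimes\sL)\to H^0(\sL)^{\oplus r}$. This map has operator norm
at most one, so the sum is at most $r\cdot h^0(\sL)$. \qed

\subsection{Lower bounds}

\begin{cor}[Existence of sections]\label{cor:lower}
If $h^1(\sL)=0$, then every locally free $\sG$ of rank $r$ satisfies
$$
h^0(\sG\otimes\sL)\ge r\cdot h^0(\sL)-C\En_A(\sG)
\quad\text{and}\quad h^1(\sG\otimes\sL)\le C\En_A(\sG).
$$
\end{cor}

\begin{proof}
The sheaves $\sG$ and $\sG^*$ have the same energy $E$. By Riemann-Roch,
$$
\chi(\sG\otimes\sL)+\chi(\sG^*\otimes\sL)=2r\chi(\sL)+2\ch_2(\sG)
\ge2r\bigl(h^0(\sL)+h^2(\sL)\bigr)-2E.
$$
By Theorem~\ref{thm:upper} and Serre duality, both $h^2(\sG\otimes\sL)$ and
$h^2(\sG^*\otimes\sL)$ are at most $r\,h^2(\sL)+CE$. Also,
$h^0(\sG^*\otimes\sL)\le r\,h^0(\sL)+CE$. It follows that
$$
h^0(\sG\otimes\sL)-h^1(\sG\otimes\sL)\ge r\,h^0(\sL)-CE.
$$
This gives the first assertion. Together with Theorem~\ref{thm:upper}, it gives
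the second.
\end{proof}

\begin{cor}[Inequality for movable classes]\label{cor:mov}
There is a number $\delta>0$ such that for every movable class $\alpha$ on $T$
with $\alpha^2>0$ and every $\alpha$-stable torsion-free sheaf $\sG$ of rank $r$,
$$
\Delta(\sG)\ge\delta\cdot\frac{\alpha^2}{(\alpha\cdot A)^2}\cdot(r^2-1).
$$
\end{cor}

\begin{proof}
We may assume that $\sG$ is locally free. Then $\sEnd(\sG)$ is
$\alpha$-semistable of degree zero, and its $\alpha$-energy is $\Delta(\sG)$. As
$\sG$ is simple and $h^1(\sO_T)=0$, Corollary~\ref{cor:lower} gives
$1\ge r^2-C\En_A(\sEnd\sG)$. Conclude by Lemma~\ref{lem:change}, using
$e^{2\rho}\le4\cosh^2\rho$.
\end{proof}

\subsection{Negative twists}

\begin{prop}[Uniform estimates]\label{prop:twist}
Let $H$ be a big, basepoint-free divisor on $T$, and let $U\subseteq T$ be the
complement of the curves of $H$-degree zero. There is a constant $C$ such that
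the following holds for every locally free $\sG$ of rank $r$ and energy
$E:=\En_H(\sG)$.
\begin{enumerate}
\item We have $h^0(\sG)\ge r-CE$.
\item We have $h^1\bigl(\sG(-kH)\bigr)\le CE$ for all $k\ge0$.
\item If $k>C(1+E)$, the restriction map
  $H^1\bigl(T,\sG(-kH)\bigr)\to H^1\bigl(U,\sG(-kH)\bigr)$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Write $d:=H^2$. The groups $H^1(\sO_T)$ and $H^1(\sO_T(-H))$ vanish, the second
because $H$ is nef and big. Corollary~\ref{cor:lower} and Lemma~\ref{lem:change}
thus give (1), as well as (2) for $k\le1$.

Let $D\in|H|$ be very general, and let $(\nu_i)$ be the slope vector of $\sG|_D$.
We have
$$
h^1\bigl(\sG(-(k+1)H)\bigr)\le h^1\bigl(\sG(-kH)\bigr)+h^0\bigl(\sG(-kH)|_D\bigr).
$$
On a curve, a semistable bundle of slope $\nu$ has no sections if $\nu<0$, and at
most $\rank\cdot(\nu+1)$ independent sections otherwise. Hence
$$
\sum_{k\ge1}h^0\bigl(\sG(-kH)|_D\bigr)\le\sum_i\ \sum_{1\le k\le\nu_i/d}(\nu_i-kd+1)
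\le\sum_i\nu_i^2\le8dE,
$$
by Proposition~\ref{prop:restr}. This proves (2).

For (3), let $\vec\mu=(\mu_i)$ be the slope vector of $\sG$. By \eqref{eq:bg}, we
have $|\mu_1|\le\sqrt{2dE}$, so we may assume that $kd\ge\mu_1+2$. Suppose that
$$
0\to\sG\to\sG'\to\sO_T(kH)\to0
$$
is an extension that does not split over $U$. We claim that every saturated
subsheaf of $\sG'$ has slope at most $kd-1$. This is clear for subsheaves of
$\sG$. A subsheaf of rank at least two has slope at most $(kd+\mu_1)/2\le kd-1$.
Any other subsheaf is of the form $\sO_T(kH-B)$, with $B$ effective, and splits
the extension outside $B$. Then $B\cdot H\ge1$, which proves the claim.

Every partial sum of $\vec\mu_H(\sG')$ is therefore bounded by the corresponding
partial sum of the decreasing vector $(kd-1,\mu_1+1,\mu_2,\dots,\mu_r)$, and the
total sums agree. By convexity of the square and by \eqref{eq:bg},
$$
2d\ch_2(\sG)+k^2d^2=2d\ch_2(\sG')\le(kd-1)^2+2\mu_1+1+\|\vec\mu\|^2 .
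$$
It follows that $kd\le1+\mu_1+dE$, so $k\le C(1+E)$.
\end{proof}

\section{Flatness criteria}\label{sec:flat}

\begin{thm}[Effective flatness criterion]\label{thm:flat}
Let $X$ be a normal projective variety of dimension $n\ge2$ with finite
$\pi_1(X_{\reg})$, an ample divisor $H$ and a resolution $\pi$. There is a
constant $C$ such that every $H$-semistable reflexive sheaf $\sE$ of degree zero
is of the form $\sF\oplus\sR$, with $\gamma^{[*]}\sF$ free and
$\rank\sR\le C\eta(\sE)^{n-1}$. If $X$ is klt, this also holds for the orbifold
Chern number $\what\eta(\sE):=-\what{\ch}_2(\sE)\cdot H^{n-2}$.
\end{thm}

\subsection{Preparation for the proof of Theorem~\ref{thm:flat}}

\begin{setting}\label{set:sc}
Let $X$ be a normal projective variety of dimension $n\ge2$ such that $X_{\reg}$
is simply connected. Let $H$ be very ample and let $\pi:\wtilde X\to X$ be a
resolution. We write $H$ also for pull-backs of $H$. A \emph{model} of a reflexive
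sheaf $\sE$ is a reflexive sheaf $\wtilde\sE$ on $\wtilde X$ that is isomorphic to
$\sE$ over a big open subset of $X$. Energies on $\wtilde X$ are taken with
$L=\beta=H$. We consider very general complete intersection surfaces
$$
S=D_1\cap\dots\cap D_{n-2},\quad D_i\in|H|,\qquad T:=\pi^{-1}(S).
$$
\end{setting}

Let $X^\circ\subseteq X_{\reg}$ be the big open set over which $\pi$ is an
isomorphism, and let $S^\circ:=S\cap X^\circ$. By the Lefschetz theorem for smooth
quasi-projective varieties, \cite[II.1.2]{GM88}, the pair $(X^\circ,S^\circ)$ is
$2$-connected. Hence $S^\circ$ and the smooth surface $T$ are simply connected.

\begin{rem}[Uniformity of constants]\label{rem:unif}
The surface $S$ has to be chosen after the sheaf. This does not affect the
constants. Indeed, let $K\subset\bC$ be a countable, algebraically closed field
over which $X$, $H$ and $\pi$ are defined. Any two surfaces $S$ that are generic
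over $K$ are conjugate under $\operatorname{Aut}(\bC/K)$. Intersection numbers,
slopes and dimensions of cohomology groups are invariant under conjugation.
Proposition~\ref{prop:twist}, and Corollary~\ref{cor:mov} with $\alpha=H$,
therefore hold on all these surfaces $T$ with the same constants.
\end{rem}

\begin{prop}[Lifting of sections]\label{prop:lift}
In Setting~\ref{set:sc}, there is a constant $C$ with the following property. Let
$\sE$ be reflexive of rank $r$, and let $S$ be very general with respect to $\sE$.
Let $\sG$ be a locally free sheaf on $T$ that is isomorphic to $\sE|_S$ over the
complement of a finite subset of $S$, and set $E:=\En_H(\sG)$. Then
$$
h^0(X,\sE)\ge r-C\cdot E\,(1+E)^{n-2}.
$$
\end{prop}

\begin{proof}
Write $X_j:=D_1\cap\dots\cap D_j$. The varieties $X_j$ are normal and the sheaves
$\sE|_{X_j}$ are reflexive, \cite[Cor.~1.1.14]{HL10}.

We first estimate cohomology on $S$. The sheaf $\pi_*\sG$ is a subsheaf of finite
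colength in $\sE|_S$. Thus $h^0(\sE|_S)\ge r-CE$. Moreover, $H^1(S,\sE(-kH)|_S)$
is a quotient of $H^1(S,\pi_*\sG(-kH))$, which is a subspace of
$H^1(T,\sG(-kH))$. Since $\sE|_S$ has depth two, restriction to the complement of
a finite set is injective on $H^1(S,\sE(-kH)|_S)$. Proposition~\ref{prop:twist}
now shows that
\begin{equation}\label{eq:h1}
h^1\bigl(\sE(-kH)|_S\bigr)\le CE\ \text{ for }k\ge0,\qquad
h^1\bigl(\sE(-kH)|_S\bigr)=0\ \text{ for }k>C(1+E).
\end{equation}

Next, let $\sE_j$ be the restriction of $\sE$ to the scheme
$m_1D_1\cap\dots\cap m_jD_j$, for positive integers $m_i$. The equations of the
$D_i$ form a regular sequence on $\sE$. Hence $\sE_j$ has a filtration with
factors
$$
\sE\bigl(-(k_1+\dots+k_j)H\bigr)|_{X_j},\qquad0\le k_i<m_i.
$$
By the lemma of Enriques-Severi-Zariski, $H^1(\sE_j(-mH))=0$ for $m\gg0$.
Choosing $m_1\ll m_2\ll\cdots$, we can thus arrange that all maps
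$H^0(\sE_j)\to H^0(\sE_{j+1})$ are surjective. Then $H^0(X,\sE)$ and
$H^0(\sE_{n-2})$ have the same image in $H^0(\sE|_S)$. The codimension of this
image is at most
$$
\sum_{0\ne(k_1,\dots,k_{n-2})\in\mathbb N^{n-2}}
h^1\bigl(\sE(-(k_1+\dots+k_{n-2})H)|_S\bigr).
$$
By \eqref{eq:h1}, the sum has at most $C(1+E)^{n-2}$ non-zero terms, each bounded
by $CE$.
\end{proof}

\begin{cor}[Sections of semistable sheaves]\label{cor:sec}
In Setting~\ref{set:sc}, let $\sE$ be semistable and reflexive, of degree zero and
rank $r$. If $\wtilde\sE$ is a model and
$\eta:=-\ch_2(\wtilde\sE)\cdot H^{n-2}$, then $h^0(\sE)$ and $h^0(\sE^*)$ are both
at least $r-C\eta^{n-1}$.
\end{cor}

\begin{proof}
The model is semistable of degree zero, so its energy is $\eta$. The sheaf
$\sG:=\wtilde\sE|_T$ is locally free, and
$\En_H(\sG)=\En_H(\sG^*)\le9^{n-2}\eta$ by Proposition~\ref{prop:restr}. Apply
Proposition~\ref{prop:lift}. As $\eta\in\frac12\mathbb N$, we have
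$\eta(1+\eta)^{n-2}\le C\eta^{n-1}$.
\end{proof}

\begin{lem}[Evaluation of sections]\label{lem:ev}
Let $\sE$ be a semistable reflexive sheaf of degree zero on a polarised normal
projective variety. Then $H^0(\sE)\otimes\sO\to\sE$ is the inclusion of a
subbundle over a big open set.
\end{lem}

\begin{proof}
Let $\sV$ be the saturation of the image, and let $\rho$ be its rank. General
sections give an injection $\sO^{\oplus\rho}\to\sV$. Since $\deg\sV\le0$, this is
an isomorphism in codimension one, and hence everywhere. Thus
$H^0(\sE)=H^0(\sV)=\bC^\rho$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flat}}

\subsubsection*{Step 1: Existence of sections}
Let $G$ be the Galois group of $\gamma$ and write $r:=\rank\sE$. The variety
$\what X$ has simply connected smooth locus, and $\what\sE:=\gamma^{[*]}\sE$ is
semistable, \cite[Lem.~3.2.2]{HL10}. Replacing $H$ by a multiple, we may assume
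that $\gamma^*H$ is very ample. Fix a resolution of $\what X$ that dominates
$\wtilde X$. The reflexive pull-back of $\pi^{[*]}\sE$ is a model of $\what\sE$.
Because $\pi^{[*]}\sE$ is locally free in codimension two, the Chern number of
this model is $|G|\cdot\eta(\sE)$. By Corollary~\ref{cor:sec}, the spaces
$$
V:=H^0(\what\sE)\quad\text{and}\quad V':=H^0(\what\sE^*)
$$
have dimension at least $r-k$, where $k:=C\eta(\sE)^{n-1}$.

\subsubsection*{Step 2: The splitting}
By Lemma~\ref{lem:ev}, the spaces $V$ and $V'$ embed into a general fibre of
$\what\sE$ and into its dual, respectively. The $G$-invariant pairing
$V\times V'\to H^0(\sO_{\what X})=\bC$ therefore has rank at least $r-2k$. Choose
$G$-invariant complements $V_0\subseteq V$ and $V_0'\subseteq V'$ to its kernels.
The composition
$$
V_0\otimes\sO_{\what X}\to\what\sE\to(V_0')^*\otimes\sO_{\what X}
$$
is an equivariant isomorphism. So $V_0\otimes\sO_{\what X}$ is an equivariant
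direct summand of $\what\sE$, of corank at most $2k$. Push forward and take
invariants. As $\gamma$ is \'etale in codimension one, we obtain
$\sE=\sF\oplus\sR$ with $\gamma^{[*]}\sF=V_0\otimes\sO_{\what X}$.

\subsubsection*{Step 3: Orbifold Chern numbers}
Assume now that $X$ is klt. It suffices to prove the estimate of Step~1 with
$\what\eta$ in place of $\eta$. Replacing $X$ by $\what X$, we may assume that
$X_{\reg}$ is simply connected. Outside a closed set of codimension at least
three, $X$ has quotient singularities, \cite[Prop.~9.3]{GKKP11}. Let
$\mathcal X\to X'$ be the canonical smooth Deligne-Mumford stack over this open
set $X'$. The number $\what\eta$ is computed from the reflexive sheaf that $\sE$
induces on $\mathcal X$.

We use the covering construction of Kresch and Vistoli \cite{KV04}. Let
$P\to\mathcal X$ be the fibre product of $n+1$ copies of
$\bP(T_{\mathcal X}\oplus\sO)$. Stabilisers act faithfully on tangent spaces, so
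the locus of points of $P$ with non-trivial stabiliser has codimension greater
than $n$. Its complement $P^\circ$ is a smooth quasi-projective variety. It is
simply connected, since it contains a bundle of products of projective spaces
over $X_{\reg}$ as a dense open subset. A general $n$-dimensional complete
intersection $Y'$ of high degree in the coarse space of $P$ lies in $P^\circ$, and
is finite over $X'$ by \cite[Lem.~3.1]{KV04}. It is smooth, hence flat over
$\mathcal X$, and it is simply connected by the Lefschetz theorem.

Let $f:Y\to X$ be the normalisation of $X$ in $\bC(Y')$. Then $Y\setminus Y'$ has
codimension at least three and $Y_{\reg}$ is simply connected. On a resolution
that is an isomorphism over $Y'$, we have
$\eta(f^{[*]}\sE)=\deg f\cdot\what\eta(\sE)$. Corollary~\ref{cor:sec} thus gives
the required number of sections of $f^{[*]}\sE$ and of its dual.

It remains to descend these sections. Let $g:Z\to X$ be the Galois closure of $f$.
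The inertia group of a prime divisor of $Z$ acts trivially on the fibre of
$g^{[*]}\sE$ at a general point of that divisor. By Lemma~\ref{lem:ev}, it acts
trivially on $H^0(g^{[*]}\sE)$. The inertia groups generate the Galois group,
because $X_{\reg}$ is simply connected. Hence $H^0(g^{[*]}\sE)=H^0(\sE)$, and
likewise for $\sE^*$. \qed

\section{Bogomolov-Gieseker inequalities}

\begin{thm}[Strong Bogomolov-Gieseker inequality]\label{thm:BGI}
In the setting of Theorem~\ref{thm:flat}, there is a number $\delta>0$ such that
$\Delta_H(\sE)\ge\delta r^{n/(n-1)}$ for every $H$-stable reflexive sheaf $\sE$ of
rank $r>|\pi_1(X_{\reg})|$.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:BGI}}

\subsubsection*{Step 1: Setup}
In Steps 1--4 we work in Setting~\ref{set:sc}. Let $\sE$ be stable and reflexive
of rank $r\ge2$, let $\wtilde\sE$ be any model, and set
$e:=\Delta(\wtilde\sE)\cdot H^{n-2}/2r$. We will show that
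\begin{equation}\label{eq:goal}
r\le C\,e\,(1+e)^{n-2}.
\end{equation}
To do so, we may assume that $r>C_0e$, for a large constant $C_0$.

The manifold $\wtilde X$ is simply connected, so the class group of $X$ is
countable. We can therefore choose $S$ very general with respect to $\wtilde\sE$
and to all reflexive twists of $\sE$ and $\sE^*$ by Weil divisors. Write
$\sG:=\wtilde\sE|_T$ and $\xi:=c_1(\sG)/r$. Refine the Harder-Narasimhan
filtration of $\sG$ to one with stable factors $\sG_j$, and use the notation of
\eqref{eq:en}. The slope vector of $\sEnd(\sG)$ consists of the differences
$\mu_i-\mu_k$, and $\ch_2(\sEnd\sG)=-\Delta(\sG)$. It follows that
\begin{equation}\label{eq:eprime}
e':=\frac{\En_H(\sEnd\sG)}{2r}
=\sum_j\Bigl(\frac{\Delta(\sG_j)}{2r_j}+\frac{r_j}{2}|\xi_j-\xi|_H^2\Bigr).
\end{equation}
The sheaf $\sEnd(\wtilde\sE)$ is semistable, of energy $2re$. Hence
$e'\le9^{n-2}e$, by Proposition~\ref{prop:restr}.

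\subsubsection*{Step 2: A line bundle on the surface}
By Corollary~\ref{cor:mov}, a factor of rank $r_j\ge2$ contributes at least
$r_j/C$ to \eqref{eq:eprime}. If $C_0$ is large, there are thus at least $r/2$
factors of rank one. The double dual $M$ of one of them satisfies
$|c_1(M)-\xi|_H^2\le4e'/r$. Since $\sum r_j(\xi_j-\xi)=0$,
Equation~\eqref{eq:en} gives
$$
\En_H(\sG\otimes M^{-1})=e'+\tfrac r2\,|c_1(M)-\xi|_H^2\le3e'.
$$

\subsubsection*{Step 3: Extension of the line bundle}
As $T$ is simply connected, $\Pic(T)$ is a lattice. The image of $\Pic(\wtilde X)$
spans a rational subspace that contains $\xi$. The distance from this subspace to
the lattice points outside it is bounded below by a positive number, which is
independent of $S$ by the argument of Remark~\ref{rem:unif}. If $C_0$ is large,
$c_1(M)$ must therefore lie in the subspace. So $M^{\otimes\ell}\cong\sN|_T$, for
some $\ell>0$ and some $\sN\in\Pic(\wtilde X)$.

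The obstruction to extracting an $\ell$-th root of $\sN|_{X^\circ}$ lies in
$H^2(X^\circ,\mathbb Z/\ell)$. This group injects into
$H^2(S^\circ,\mathbb Z/\ell)$, where the obstruction vanishes. A root thus exists.
It agrees with $M$ on $S^\circ$, because $S^\circ$ is simply connected. Let $\sM$
be its reflexive extension to $X$.

\subsubsection*{Step 4: Conclusion in the simply connected case}
Apply Proposition~\ref{prop:lift} to the stable sheaf
$\sE':=(\sE\otimes\sM^*)^{**}$ and the bundle $\sG\otimes M^{-1}$, and also to
their duals. Both $h^0(\sE')$ and $h^0(\sE'^*)$ are at least $r-Ce(1+e)^{n-2}$.
One of the two sheaves has non-positive slope. Being stable of rank at least two,
it has no sections. This proves \eqref{eq:goal}. Distinguishing the cases $e\le1$
and $e\ge1$, we find $e\ge r^{1/(n-1)}/C$.

\subsubsection*{Step 5: Proof in general}
Let $N:=|\pi_1(X_{\reg})|$ and $e:=\Delta_H(\sE)/2r$. Choose a stable, saturated
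subsheaf $\sV\subseteq\gamma^{[*]}\sE$ of the same slope as $\gamma^{[*]}\sE$, and
let $\rho$ be its rank. The sum of its Galois conjugates descends to a subsheaf of
$\sE$ of the same slope as $\sE$, which must have full rank. Hence
$\rho\ge r/N>1$.

Take the model of $\gamma^{[*]}\sE$ used in the proof of Theorem~\ref{thm:flat}.
Its normalised discriminant $\Delta\cdot H^{n-2}/2r$ equals $Ne$. The saturated
subsheaf defined by $\sV$ is a model $\wtilde\sV$ of $\sV$. Both $\wtilde\sV$ and
the quotient are semistable of the same slope, so the Hodge index theorem and the
Bogomolov-Gieseker inequality give $\Delta(\wtilde\sV)\cdot H^{n-2}/2\rho\le Ne$.
By Step~4, we have $Ne\ge(r/N)^{1/(n-1)}/C$. Multiply by $2r$ to conclude. \qed

\section{Optimality}

\begin{thm}[Optimality]\label{thm:opt}
Let $X$ be a projective manifold of dimension $n\ge2$, with an ample divisor $H$.
\begin{enumerate}
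\item There are stable reflexive sheaves with $c_1=0$ and arbitrarily large rank
  $r$ such that $0<\eta\le Cr^{1/(n-1)}$, and hence
  $\Delta_H\le2Cr^{n/(n-1)}$.
\item If the algebraic fundamental group of $X$ is infinite, there are semistable
  reflexive sheaves with $c_1\equiv0$, fixed $\eta$ and arbitrarily large rank
  that have no non-zero flat direct summand.
\end{enumerate}
\end{thm}

\begin{rem}[Stable counterexamples]
Without the assumption on the fundamental group, Theorems~\ref{thm:A} and
\ref{thm:B} can fail even for stable bundles. Let $\sV$ be a stable bundle of rank
$k$ and degree one on an elliptic curve $B$. Polarise $B\times B$ by the sum of
the two fibre classes. Then $p_1^*\sV\otimes p_2^*\sV^*$ is stable, of degree zero
and rank $k^2$. It has $\eta=1$ and $\Delta=0$.
\end{rem}

\subsection{Preparation for the proof of Theorem~\ref{thm:opt}}

We may assume that $H$ is very ample. Write $d:=H^n$ and $N:=2^{n-1}d$.

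\begin{lem}[Subsheaves of bounded degree]\label{lem:const}
Let $\sV\subset\sO_X^{\oplus r}$ be saturated, of rank $\rho$ and degree
$-p\ge-d$. Then there are subspaces $W\subseteq W'\subseteq\bC^r$ with
$$
W\otimes\sO_X\subseteq\sV\subseteq W'\otimes\sO_X,\qquad
\dim W\ge\rho-N,\quad\dim W'\le\rho+N.
$$
If $p=0$, we can take $W=W'$.
\end{lem}

\begin{proof}
Let $\sQ$ be a torsion-free sheaf of degree $p$ that is generically generated by
global sections. All its quotients have non-negative degree, so it does not
contain $\sO_X(2H)$. Restriction to a general member of $|2H|$ is thus injective
on sections. Repeating the argument, we reach a curve on which $\sQ$ is
generically generated and has degree $2^{n-1}p$. Hence
$h^0(\sQ)\le\rank\sQ+2^{n-1}p$. Apply this to $\sQ=\sO_X^{\oplus r}/\sV$ and to
$\sQ=\sV^*$. Let $W$ be the kernel of $\bC^r\to H^0(\sO_X^{\oplus r}/\sV)$, and let
$W'$ be the annihilator of the kernel of $(\bC^r)^*\to H^0(\sV^*)$.
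\end{proof}

\subsection{Proof of Theorem~\ref{thm:opt}}

\subsubsection*{Step 1: Construction}
Fix general divisors $D_1,D_2\in|H|$. For $c\gg0$, the spaces
$H^0(\sO_{D_i}(cH))$ have the same dimension $r\sim d\,c^{n-1}/(n-1)!$. Bases of
these spaces give surjections
$$
\phi_i:\sO_X^{\oplus r}\to\sO_{D_i}(cH).
$$
The kernel $\sK$ of $\phi_1$ is locally free. Its dual satisfies
$\sO_X^{\oplus r}\subset\sK^*\subset\sO_X(D_1)^{\oplus r}$, and is obtained from
$\sO_X^{\oplus r}$ by allowing a simple pole along $D_1$ in the direction
$\phi_1$. The map $\phi_2$ extends to $\sK^*\to\sO_{D_2}((c+1)H)$. Let $\sE_c$ be
the kernel of this extension. It is reflexive, with $c_1=0$. The image of the
extension contains $\sO_{D_2}(cH)$, and
$\ch_2(\sO_{D_i}(cH))=(c-\frac12)H^2$. Therefore,
$$
(2c-1)d\le\eta(\sE_c)\le2cd.
$$

\subsubsection*{Step 2: Stability}
A saturated subsheaf of $\sE_c$ of rank $0<\rho<r$ agrees generically with a
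saturated subsheaf $\sV\subset\sO_X^{\oplus r}$, of degree $-p\le0$. Its own degree
is
$$
-p+\varepsilon_1d-\varepsilon_2d,\qquad\varepsilon_i\in\{0,1\}.
$$
Here $\varepsilon_1=1$ if and only if $\sV$ contains the direction $\phi_1$ at the
generic point of $D_1$, and $\varepsilon_2=1$ if and only if $\phi_2$ is non-zero
on $\sV$. Suppose that this degree is non-negative. Then $p\le d$, and
Lemma~\ref{lem:const} applies. Observe that $\varepsilon_2=1$ whenever $W\ne0$,
since $\phi_2$ is injective on constant sections.

If $\varepsilon_1=0$, then $p=\varepsilon_2=0$. But $p=0$ implies
$\dim W=\rho>0$, a contradiction. If $\varepsilon_1=1$, then $W'=\bC^r$, because
the values of $\phi_1$ span $\bC^r$. For $r>2N$ this forces $W\ne0$, so
$\varepsilon_2=1$ and $p=0$. Then $\sV=W'\otimes\sO_X$ has rank $r$, again a
contradiction. Hence $\sE_c$ is stable for $c\gg0$, which proves (1).

\subsubsection*{Step 3: Infinite fundamental groups}
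Fix $c\ge2$ such that $\sE_c$ is stable and $cH|_{D_2}-K_{D_2}$ is ample, with
$h^0(\sO_{D_2}(cH))>0$. Let $\sV$ be a non-trivial, irreducible, unitary flat
bundle. Since $\sK^*/\sO_X^{\oplus r}\cong\sO_{D_1}((1-c)H)$, we have
$H^0(\sV^*\otimes\sK^*)=0$. On the other hand,
$H^0(\sV^*\otimes\sO_{D_2}(cH))\ne0$, by Nakano vanishing and Riemann-Roch. The
sequence defining $\sE_c$ then shows that $\Ext^1(\sV,\sE_c)\ne0$.

If the algebraic fundamental group is infinite, there are infinitely many
pairwise non-isomorphic bundles $\sV_1,\sV_2,\dots$ of this kind. Choose an
extension
$$
0\to\sE_c\to\sG_\ell\to\sV_1\oplus\dots\oplus\sV_\ell\to0
$$
all of whose components are non-zero. The sheaf $\sG_\ell$ is reflexive and
semistable, with $c_1\equiv0$ and $\eta(\sG_\ell)=\eta(\sE_c)$. A non-zero flat
direct summand would be semistable with vanishing Chern classes. By
\cite[Sect.~3]{Sim92}, it would contain an irreducible unitary flat subbundle
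$\sV'$. This bundle has no non-zero map to the stable, non-flat sheaf $\sE_c$. So
$\sV'$ maps isomorphically to one of the $\sV_i$ and splits the corresponding
component of the extension. This contradiction proves (2). \qed

\begin{thebibliography}{GKKP11}

\bibitem[Bra21]{Bra21} L.~Braun, \emph{The local fundamental group of a Kawamata
log terminal singularity is finite}, Invent. Math. 226 (2021).

\bibitem[Che25]{Che25} X.~Chen, \emph{Admissible Hermitian-Yang-Mills connections
over normal varieties}, Math. Ann. (2025).

\bibitem[Del23]{Del23} H.~Dell, \emph{Stability conditions on free abelian
quotients}, arXiv:2307.00815.

\bibitem[DLP85]{DLP85} J.-M.~Dr\'ezet and J.~Le Potier, \emph{Fibr\'es stables et
fibr\'es exceptionnels sur $\bP_2$}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

\bibitem[Don85]{Don85} S.~K.~Donaldson, \emph{Anti self-dual Yang-Mills
connections over complex algebraic surfaces and stable vector bundles}, Proc.
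London Math. Soc. 50 (1985).

\bibitem[DRY06]{DRY06} M.~R.~Douglas, R.~Reinbacher and S.-T.~Yau, \emph{Branes,
bundles and attractors: Bogomolov and beyond}, arXiv:math/0604597.

\bibitem[FLZ22]{FLZ22} L.~Fu, C.~Li and X.~Zhao, \emph{Stability manifolds of
varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[GKKP11]{GKKP11} D.~Greb, S.~Kebekus, S.~J.~Kov\'acs and T.~Peternell,
\emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).

\bibitem[GKP16]{GKP16} D.~Greb, S.~Kebekus and T.~Peternell, \emph{Movable curves
and semistable sheaves}, Int. Math. Res. Not. (2016), arXiv:1408.4308.

\bibitem[GM88]{GM88} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory},
Springer, 1988.

\bibitem[Gro96]{Gro96} M.~Gromov, \emph{Positive curvature, macroscopic dimension,
spectral gaps and higher signatures}, in: Functional analysis on the eve of the
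21st century, Vol.~II, Birkh\"auser, 1996.

\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces
of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[Jin26]{Jin26} S.~Jinnouchi, \emph{The Kobayashi-Hitchin correspondence for
nef and big classes}, arXiv:2603.10312.

\bibitem[Kos20]{Kos20} N.~Koseki, \emph{On the Bogomolov-Gieseker inequality for
hypersurfaces in the projective spaces}, arXiv:2008.09799.

\bibitem[KV04]{KV04} A.~Kresch and A.~Vistoli, \emph{On coverings of
Deligne-Mumford stacks and surjectivity of the Brauer map}, Bull. London Math.
Soc. 36 (2004).

\bibitem[Lan04]{Lan04} A.~Langer, \emph{Semistable sheaves in positive
characteristic}, Ann. of Math. 159 (2004).

\bibitem[LT18]{LT18} S.~Lu and B.~Taji, \emph{A characterization of finite
quotients of Abelian varieties}, Int. Math. Res. Not. (2018).

\bibitem[Muk87]{Muk87} S.~Mukai, \emph{On the moduli space of bundles on K3
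surfaces I}, in: Vector bundles on algebraic varieties (Bombay, 1984), Tata
Institute, 1987.

\bibitem[Rei88]{Rei88} I.~Reider, \emph{Vector bundles of rank 2 and linear systems
on algebraic surfaces}, Ann. of Math. 127 (1988).

\bibitem[Sim92]{Sim92} C.~T.~Simpson, \emph{Higgs bundles and local systems}, Publ.
Math. IH\'ES 75 (1992).

\bibitem[ZZZ26]{ZZZ26} C.~Zhang, S.~Zhang and X.~Zhang, \emph{Non-abelian Hodge
correspondence over singular K\"ahler spaces}, arXiv:2601.13071.

\end{thebibliography}

\end{document}
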